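# Smooth orbit equivalence rigidity for Anosov affine connections and Gaussian thermostats on surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth orbit equivalence between the Anosov geodesic flows of two affine connections on closed orientable surfaces comes from a projective diffeomorphism of the surfaces. In particular, an Anosov Gaussian thermostat is determined by its flow up to the obvious gauge, which answers questions of Echevarría Cuesta. Also, an Anosov projective structure is determined by the marked multipliers of its closed geodesics. We need no curvature condition and no invariant volume. The proof moves the Carleman estimate of Paternain–Salo and Assylbekov–Rea to twistor space and uses it to extend the orbit equivalence holomorphically.

## 1. Introduction

Surfaces are closed, connected and orientable, and smooth means $C^\infty$.

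Let $\nabla$ be an affine connection on a surface $M$. Its oriented geodesics foliate the circle bundle $\pi:SM=(TM\setminus 0)/\mathbb R_+\to M$. Parametrizing them by arc length for an auxiliary metric $g$ gives a flow $\varphi_t$ with generator $F$. We call $\nabla$ *Anosov* if this flow is Anosov. This does not depend on $g$.

A *smooth orbit equivalence* is a diffeomorphism $\phi:SM_1\to SM_2$ with $d\phi(F_1)\in\mathbb R_+F_2$. A diffeomorphism $f:M_1\to M_2$ is *projective* if it maps unparametrized geodesics to unparametrized geodesics. Its lift $f_*:SM_1\to SM_2$ is then a smooth orbit equivalence.

A *Gaussian thermostat* $(g,E)$, where $E$ is a vector field, is the flow $D_t\dot\gamma=E-\langle E,\dot\gamma\rangle\dot\gamma$, $|\dot\gamma|=1$. Its trajectories are the geodesics of the Weyl connection
$$\nabla_YW=D_YW+\langle E,Y\rangle W+\langle E,W\rangle Y-\langle Y,W\rangle E. \tag{1}$$
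It is Anosov if $K_E=K-\operatorname{div}E<0$ [Wo]. An Anosov Gaussian thermostat preserves no smooth volume unless $E^\flat$ is exact [DP].

### Previous results

For two Levi-Civita connections, the rigidity of orbit equivalences reduces to marked length spectrum rigidity. This is due to Otal [O] and Croke [C] in negative curvature, and to Guillarmou, Lefeuvre and Paternain [GLP] for Anosov surfaces. See also [BMP].

For dissipative flows, the best result I know is due to Echevarría Cuesta [EC]. Suppose two Gaussian thermostats with $K_E<0$ are related by a smooth orbit equivalence isotopic to the identity. He proves that the metrics are conformally equivalent. If one of the forms $E^\flat$ is closed, he also proves that the two forms differ by an exact form. He leaves open:

1. whether $K_E<0$ can be replaced by the Anosov property;
2. whether the closedness assumption is needed;
3. what a conjugacy gives beyond an orbit equivalence, and what form $\phi$ must have;
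4. what happens for forces of higher degree in the velocity, such as those of general affine connections, where his method does not apply.

### New results

We answer 1–3, and we answer 4 for all affine connections.

**Theorem 1.** *Let $(M_1,\nabla_1)$ and $(M_2,\nabla_2)$ be surfaces with Anosov affine connections, and let $\phi:SM_1\to SM_2$ be a smooth orbit equivalence. Then there are a projective diffeomorphism $f:M_1\to M_2$ and $\tau\in C^\infty(SM_1)$ such that*
$$\phi(p)=\varphi^{2}_{\tau(p)}(f_*p).$$

**Corollary 2.** *Two Anosov Gaussian thermostats $(M_j,g_j,E_j)$ are smoothly orbit equivalent if and only if there are a diffeomorphism $f$ and $u\in C^\infty(M_1)$ with*
$$f^*g_2=e^{2u}g_1,\qquad f^*E_2^\flat=E_1^\flat-du .$$
*They are smoothly conjugate if and only if this holds with $u=0$.*

For an Anosov connection, each nontrivial free homotopy class $c$ of oriented loops contains exactly one closed geodesic. Let $\Lambda_\nabla(c)>1$ be the expanding eigenvalue of its linearized Poincaré map. This is the projective version of the marked Poincaré determinant, studied for Riemannian metrics in [BEHLW].

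**Corollary 3.** *If two Anosov connections on $M$ satisfy $\Lambda_{\nabla_1}=\Lambda_{\nabla_2}$, then they are related by a projective diffeomorphism isotopic to the identity.*

Reversibility is essential in Theorem 1. A weak constant magnetic field on a hyperbolic surface gives a flow that is smoothly orbit equivalent to the geodesic flow, but no diffeomorphism of the surface maps its trajectories to geodesics.

### Method

Following Paternain and Salo [PS], Assylbekov and Rea [AR] split the generator of a Gaussian thermostat as $F=\mu_++\mu_-$. The commutator $[\mu_+,\mu_-]$ produces $K_E$. When $K_E<0$, weighting the $k$-th vertical Fourier mode by a large power of $k$ gives a Carleman estimate that absorbs bounded lower order terms.

We view that mode as the boundary value of $e^{-kr}u_k$ on a disc bundle $Z$. Since $\int_0^\infty e^{-2kr}r^{2s-1}dr=\Gamma(2s)(2k)^{-2s}$, powers of $k$ correspond to powers of $r$. The commutator identity becomes the statement that $-\log r$ has Levi form $\operatorname{diag}(1,-K_E)$ at the boundary. In this form the weight can be corrected so that it works for every Anosov connection (§§2–3).

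The resulting Carleman estimates extend $\phi$ holomorphically (§§4–5). The image of each fibre then bounds a holomorphic disc, and a winding number count shows that it is a fibre (§6). The idea of recovering points as holomorphic discs goes back to LeBrun and Mason [LM].

## 2. Dynamical preliminaries

Fix $g$ and an orientation of $M$. Let $X$ and $V$ be the geodesic and vertical vector fields of $g$, and let $H=[V,X]$. Then $[V,H]=-X$ and $[X,H]=KV$. Since $\nabla-D$ is a tensor,
$$F=X+\lambda V,$$
where $\lambda(x,v)$ is a cubic form in $v$. Thus $\lambda$ has only the Fourier modes $\pm1,\pm3$. The flip $\iota(x,v)=(x,-v)$ satisfies $\iota_*F=-F$ and $\iota_*V=V$.

Put $\sigma=V\lambda$ and $V'=[F,V]=-H-\sigma V$. Then $F,V,V'$ is a frame, and
$$[F,V']\equiv-\sigma V'-\mathbb KV \pmod F,\qquad \mathbb K=K-H\lambda+\lambda^2+F\sigma. \tag{2}$$
For a Gaussian thermostat, $\mathbb K=K_E$.

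Assume that $\nabla$ is Anosov, and split $Q=T(SM)/\mathbb RF=Q^s\oplus Q^u$. We use two known facts.

**(D1)** [Gh] The surface has genus at least two, and the flow is topologically orbit equivalent to the geodesic flow of a hyperbolic surface. Hence the following hold on $S\widetilde M$. We have $d(\varphi_tp,p)\to\infty$ uniformly as $|t|\to\infty$. Each nontrivial element of $\pi_1M$ translates exactly one orbit forwards. These orbits are dense.

**(D2)** [DP, Lemma 4.1] In the decomposition $V=V^s+V^u$ in $Q$, both components are nowhere zero.

Define $V_p(t)=d\varphi_{-t}V(\varphi_tp)\in Q_p$, and write
$$V_p(t)=a^s(p,t)V^s(p)+a^u(p,t)V^u(p).$$
The functions $a^s,a^u$ are positive multiplicative cocycles. They are smooth in $t$, with jointly continuous $t$-derivatives. Write $a^{s/u}(p,t)=\exp\int_0^t\alpha^{s/u}(\varphi_{t'}p)\,dt'$. By (2), both $\alpha^s$ and $\alpha^u$ solve
$$F\alpha+\alpha^2+\sigma\alpha+\mathbb K=0. \tag{3}$$
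By the Anosov property, $a^s$ grows exponentially as $t\to+\infty$ and $a^u$ grows exponentially as $t\to-\infty$, uniformly in $p$. Each decays in the opposite direction. Since $V$ and $V'$ are independent in $Q$, the difference $\alpha^s-\alpha^u$ never vanishes. It is therefore positive. This proves:

**Lemma 4.** *The map $t\mapsto\mathbb R_+V_p(t)$ is a diffeomorphism from $\mathbb R$ onto the set of rays in the open quadrant spanned by $V^u(p)$ and $V^s(p)$. It runs from the unstable edge to the stable edge.*

**Lemma 5.** *For $y\in\widetilde M$, the map $(v,t)\mapsto\pi\varphi_t(v)$ is a diffeomorphism $S_y\widetilde M\times(0,\infty)\to\widetilde M\setminus\{y\}$.*

*Proof.* Consider the map $tv\mapsto\pi\varphi_t(v)$ on $T_y\widetilde M$. It is a local homeomorphism at $0$, by the existence of normal neighbourhoods. It is a local diffeomorphism elsewhere, because Lemma 4 gives $d\varphi_tV\notin\operatorname{span}(F,V)$ for $t\neq0$. It is proper by (D1). So it is a covering of a plane, and hence bijective. ∎

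The next lemma replaces the hypothesis $K_E<0$, which corresponds to $m=1$.

**Lemma 6.** *There is a smooth function $m>0$ on $SM$ with $m\circ\iota=m$ and*
$$\mathcal Jm:=F^2m+\sigma Fm+\mathbb Km<0 .$$

*Proof.* Let $h=1/(\alpha^s-\alpha^u)$, and put
$$m^s(p)=\int_0^\infty\frac{h(\varphi_tp)}{a^s(p,t)}\,dt,\qquad m^u(p)=\int_{-\infty}^0\frac{h(\varphi_tp)}{a^u(p,t)}\,dt .$$
These functions are positive and continuous. They satisfy $Fm^s=\alpha^sm^s-h$ and $Fm^u=\alpha^um^u+h$. For $m_0=m^s+m^u$ we get $Fm_0=\alpha^sm^s+\alpha^um^u$, and then (3) gives $\mathcal Jm_0=-1$.

The functions $m_0,Fm_0,F^2m_0$ are continuous. A partition of unity and mollification in flow boxes therefore give a smooth $m_1>0$ with $\mathcal Jm_1<0$. Since $\sigma$ is odd and $\mathbb K$ is even, $\mathcal J$ commutes with $\iota^*$. Take $m=m_1+m_1\circ\iota$. ∎

Call a smooth orbit equivalence *normalized* if $d\phi(V_1)\in\mathbb R_+V_2+\mathbb RF_2$ everywhere.

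**Lemma 7.** *Let $\phi$ be a smooth orbit equivalence. For one of the two orientations of $M_2$, there is a smooth $\tau$ such that $p\mapsto\varphi^2_{\tau(p)}\phi(p)$ is a normalized smooth orbit equivalence. Every normalized smooth orbit equivalence commutes with the flips.*

*Proof.* Orient $SM_j$ by $(F,V,V')$. This does not depend on the connection or on the orientation of $M_j$. Every diffeomorphism $SM_1\to SM_2$ preserves these orientations. Indeed, it is isotopic to a fibre-preserving one [Wa], the two Euler numbers are nonzero and have the same sign, and the Euler number changes sign with the orientation of the total space.

The map $d\phi$ preserves $Q^s$ and $Q^u$, and $V\wedge V'=(\alpha^u-\alpha^s)V^s\wedge V^u$. So $d\phi$ sends $V_1^s$ and $V_1^u$ to multiples of $V_2^s$ and $V_2^u$ of the same sign. Reversing the orientation of $M_2$ replaces $V_2$ by $-V_2$, so we may assume that this sign is positive. Then $d\phi$ maps the quadrants of Lemma 4 onto each other.

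By Lemma 4, there is a unique $\tau(p)$ with $d\phi V_1(p)\in\mathbb R_+V_{\phi(p)}(\tau(p))$ in $Q$. It is smooth by the implicit function theorem. The map $\phi'(p)=\varphi^2_{\tau(p)}\phi(p)$ satisfies the normalization condition. Moreover $\phi'(\varphi^1_tp)=\varphi^2_{T(t)}\phi(p)$, where $T$ is determined by
$$d\phi\,V_p(t)\in\mathbb R_+V_{\phi(p)}(T(t)).$$
Lemma 4 gives $T'>0$. Since $d\phi'$ is invertible on $Q$, the map $\phi'$ is a local diffeomorphism with $d\phi'F_1\in\mathbb R_+F_2$. It is homotopic to $\phi$, so it is a diffeomorphism.

Now let $\phi$ be normalized. Then $k=\phi^{-1}\iota\phi\iota$ is a normalized self orbit equivalence. It is isotopic to the identity because $\iota$ is. Lifting the isotopy gives a lift $\tilde k$ to $S\widetilde M_1$ that commutes with $\pi_1M_1$ and moves points a bounded distance.

By (D1), $\tilde k$ preserves each orbit translated by a deck transformation. So $\tilde k(p)=\varphi_{t(p)}p$ on a dense set, with $t$ bounded. Passing to limits, this holds for all $p$. The bounded function $t$ is uniquely determined, hence continuous, and hence smooth, as one sees in a flow box. Thus $d\tilde k=d\varphi_{t(p)}$ on $Q_p$. The normalization and Lemma 4 force $t=0$. ∎

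From now on $\phi$ is normalized, so it descends to $\mathbb PM_j=SM_j/\iota$. To prove Theorem 1 we must show that $\phi=f_*$.

## 3. The twistor space and its weight

### The complex structure

We recall the twistor space of a connection [OR], in a form close to [BP]. Let $Z$ be the open unit disc bundle in $TM\otimes_{\mathbb C}TM$. Its boundary is $\mathbb PM$. The map
$$SM\times[0,\infty)\to\overline Z,\qquad (v,r)\mapsto e^{-2r}v\otimes v,$$
is a double cover of the complement of the zero section. We compute on this cover.

Write $F=\sum_{k=\pm1,\pm3}F^{(k)}$ with $[V,F^{(k)}]=ikF^{(k)}$. For Gaussian thermostats, $F^{(\pm1)}$ are the operators $\mu_\pm$ of [AR]. Set
$$F_r=\sum_ke^{-kr}F^{(k)},\qquad T^{0,1}Z=\operatorname{span}_{\mathbb C}(V+i\partial_r,\ F_r).$$
The two generators commute, and their span is flip invariant.

Let $z$ be an isothermal coordinate and $\theta$ the angle of $v$. Put $\zeta=\theta+ir$, and let $\nu=e^{2i\zeta}$ be the fibre coordinate on $Z$. In these coordinates the span equals that of
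$$\partial_{\bar\nu}\qquad\text{and}\qquad \partial_{\bar z}+\nu\partial_z+P(z,\nu)\partial_\nu ,$$
where $P$ is smooth in $z$ and a cubic polynomial in $\nu$. So it extends across $\nu=0$ and defines an integrable complex structure $J$ on $Z$.

The fibres are holomorphic discs. The quotient complex structure on $TZ/\ker d\pi\cong\pi^*TM$ has $(0,1)$-line spanned by $\partial_{\bar z}+\nu\partial_z$ with $|\nu|<1$, so it is positively oriented. Consequently:

**(P)** If $\delta:\mathbb D\to Z$ is holomorphic, then at each point $d(\pi\circ\delta)$ is either zero or an orientation-preserving isomorphism.

### The weight

Consider the frame
$$A=rV,\qquad R=r\partial_r,\qquad B=rV',\qquad F .$$
Let $\mathcal V$ be its span over the functions that are smooth up to $r=0$. It consists of the vector fields that are multiples of $F$ at $r=0$. It is a Lie algebra, and $r\mathcal V$ is an ideal.

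Since $F_r=F-irV'+O(r^2)$, the matrix of $J$ in this frame is smooth up to $r=0$. Modulo $r\mathcal V$ we have $JA=R$ and $JB=F$. By (2), also modulo $r\mathcal V$,
$$[R,A]=A,\qquad [A,B]=0,\qquad [F,A]=B,\qquad [F,B]=-\mathbb KA-\sigma B. \tag{4}$$

Let $\psi$ be a smooth function on $Z$ that equals $-\log(rm)$ for small $r$. It is an exhaustion. Put $\eta=-d\psi\circ J$ and $\omega=d\eta=2i\partial\bar\partial\psi$.

**Lemma 8.** *In the frame $A,R,B,F$, the form $\omega(\cdot,J\cdot)$ is smooth up to $r=0$ and positive definite there.*

*Proof.* The values of $\eta$ on the frame are smooth up to $r=0$, and hence so are those of $\omega$. Put $\kappa=Fm/m$. At $r=0$,
$$\eta(A)=1,\qquad \eta(B)=\kappa,\qquad \eta(R)=\eta(F)=0 .$$
Using (4), at $r=0$ we find
$$\omega(A,R)=1,\quad \omega(A,B)=0,\quad \omega(A,F)=\kappa,\quad \omega(B,F)=-F\kappa-\sigma\kappa-\mathbb K .$$
So in the complex basis $A,B$ the Hermitian form has matrix
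$$\begin{pmatrix}1&\kappa\\ \kappa&-F\kappa-\sigma\kappa-\mathbb K\end{pmatrix}.$$
Its determinant is $-\mathcal Jm/m>0$. ∎

Fix a Hermitian metric $G$ on $Z$ that equals the Kähler metric $\omega(\cdot,J\cdot)$ outside a compact set $Z_0$. We write "near infinity" for "outside a compact subset of $Z$". Near infinity $e^{-\psi}\asymp r$, and the volume form is comparable to $r^{-3}dr\,d\mathrm{vol}_{SM}$. We also have bounded geometry:

**(BG)** Every $q\in Z$ is the centre of a holomorphic chart onto the unit ball of $\mathbb C^2$ in which $G$ is comparable to the Euclidean metric, and $G$ and $\psi-\psi(q)$ are bounded in each $C^k$. All bounds are uniform in $q$.

To see this at $q=(p_0,r_0)$ with $r_0$ small, take flow box coordinates $(t,x^1,x^2)$ from a fixed finite atlas, translated so that $p_0=0$. Use the coordinates $(t,x^1/r_0,x^2/r_0,\log(r/r_0))$ on a ball of fixed size. There the frame $A,R,B,F$ and its dual frame are bounded in each $C^k$, uniformly in $q$. So is any given function that is smooth up to $r=0$. Hence $J$, $G$, $G^{-1}$ and $\psi-\psi(q)$ are uniformly bounded in each $C^k$. Now apply the Newlander–Nirenberg theorem, which is uniform on such bounded families [NW].

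In particular, $G$ is complete and has bounded curvature.

### An almost holomorphic extension

**Lemma 9.** *The map $\phi$ extends to a smooth map $\Psi_0$ from a collar of $\partial Z_1$ in $\overline Z_1$ to $\overline Z_2$ such that $r\circ\Psi_0\asymp r$ and $|\bar\partial\Psi_0|_G=O(r^n)$ for all $n$.*

*Proof.* Call a function *flat* if it vanishes to infinite order at $r=0$. A function that vanishes at $r=0$, and is annihilated by $V+i\partial_r$ up to a flat error, is flat.

Let $x$ be a local submersion from $SM$ to $\mathbb R^2$ with $Fx=0$. Then $Vx$ and $V'x=FVx$ form a basis of $\mathbb R^2$. By Borel's lemma, choose a smooth $\mathbb C^2$-valued function $\tilde x$ with Taylor series $\sum_k(ir)^kV^kx/k!$. Then $(V+i\partial_r)\tilde x$ is flat. By the preceding remark, so is $F_r\tilde x$.

The form $r^{-1}d\tilde x$ is smooth on $\mathcal V$. At $r=0$ it sends $A,R,B,F$ to $Vx,\ iVx,\ V'x,\ iV'x$. So for small $r$ it is a uniformly invertible real linear map onto $\mathbb C^2$. It is complex linear up to a flat error.

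Since $\operatorname{Im}\tilde x=r(Vx+O(r))$, the map
$$\hat x=\Big(\operatorname{Re}\tilde x,\ \frac{\operatorname{Im}\tilde x}{|\operatorname{Im}\tilde x|},\ |\operatorname{Im}\tilde x|\Big)\in\mathbb R^2\times S^1\times[0,\infty)$$
is smooth up to $r=0$, where it equals $(x,Vx/|Vx|,0)$. At $r=0$, the $F$-derivative of its second component and the $r$-derivative of its third component are nonzero. So $\hat x$ is a local diffeomorphism of manifolds with boundary.

Choose such an $x_2$ on $SM_2$, and put $x_1=x_2\circ\phi$. Because $\phi$ is normalized, $\hat x_1=\hat x_2\circ\phi$ at $r=0$. Thus $\Psi_0=\hat x_2^{-1}\circ\hat x_1$ is a local extension of $\phi$ with $\tilde x_2\circ\Psi_0=\tilde x_1$. It has the two required properties.

Its Taylor series at $r=0$ does not depend on the choices. Indeed, any other choice has the form $x_j'=\Gamma\circ x_j$ for a local diffeomorphism $\Gamma$ of $\mathbb R^2$. Let $\tilde\Gamma$ be an almost analytic extension of $\Gamma$. Then $\tilde x_j'-\tilde\Gamma\circ\tilde x_j$ is flat by the first remark. So $\tilde x_2'\circ\Psi_0-\tilde x_1'$ is flat, which proves the claim.

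Finally, embed $\mathbb PM_2$ in a Euclidean space, average the local extensions with a partition of unity, and project back. This changes each local extension only by a flat term. ∎

## 4. The Carleman estimate on twistor space

For $s\in\mathbb R$, let $L^2_s$ denote the functions or forms on $Z$ with finite norm
$$\|\beta\|_s^2=\int_Z|\beta|^2e^{-2s\psi}\,d\mathrm{vol}_G .$$
Let $\bar\partial_s^*$ be the corresponding adjoint of $\bar\partial$. There is a constant $C$ such that every smooth $(0,1)$-form $\beta$ with compact support in $Z\setminus Z_0$ satisfies
$$(|s|-C)\|\beta\|_s^2\le\|\bar\partial\beta\|_s^2+\|\bar\partial_s^*\beta\|_s^2. \tag{5}$$

This follows from the Bochner–Kodaira–Nakano inequality [D, Ch. VII], which bounds the right side from below by $\langle[i\Theta,\Lambda_\omega]\beta,\beta\rangle_s$. The weight has curvature $i\Theta=s\omega$, and on a complex surface $[s\omega,\Lambda_\omega]=s(p+q-2)$ on $(p,q)$-forms. For $s<0$, use $(p,q)=(0,1)$. For $s>0$, view $\beta$ as a $(2,1)$-form with values in the anticanonical bundle, whose curvature is bounded.

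**Lemma 10.** *For $|s|$ large, the following hold.*

*(a) The range of $\bar\partial$ on $L^2_s$ functions is closed, and has finite codimension in the space of $\bar\partial$-closed $(0,1)$-forms in $L_s^2$.*

*(b) If $\beta$ lies in this range and is supported outside a certain compact set depending on $s$, then the minimal solution of $\bar\partial v=\beta$ satisfies $\|v\|_s\le2\|\beta\|_s$.*

*Proof.* Let $\Box=\bar\partial\bar\partial^*_s+\bar\partial^*_s\bar\partial$ on $(0,1)$-forms. Since $G$ is complete, compactly supported smooth forms are dense in its form domain [D, Ch. VIII]. So (5) holds for all forms in that domain that vanish near $Z_0$.

Let $\mu$ be in the essential spectrum of $\Box$. Take unit vectors $\beta_n$ tending weakly to $0$ with $(\Box-\mu)\beta_n\to0$. By ellipticity and Rellich's lemma, $\beta_n\to0$ in $H^1_{\rm loc}$. Cutting off near $Z_0$ and applying (5) gives $\mu\ge|s|-C$.

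For large $|s|$, the spectral projector $\Pi$ of $\Box$ onto $[0,1]$ therefore has finite rank. The Hodge decomposition gives (a). The minimal solution is $v=\bar\partial_s^*\Box^{-1}\beta$, and
$$\|v\|_s^2=\langle\Box^{-1}\beta,\beta\rangle_s\le\|\beta\|_s^2+C_s\|\Pi\beta\|_s^2 .$$
Since $\Pi$ has finite rank, the last term is at most $\|\beta\|_s^2$ when $\beta$ is supported outside a large compact set. ∎

Let $\mathcal H_s$ be the Hilbert space of holomorphic functions in $L_s^2$. By (BG) and Cauchy's estimates,
$$|w|+|dw|_G\le C_se^{s\psi}\|w\|_s\qquad(w\in\mathcal H_s). \tag{6}$$
The standard peak function construction of Hörmander and Tian gives a converse.

**Lemma 11.** *There are $s>0$ and $c_0>0$ with the following property. For every closed subspace $\mathcal H\subset\mathcal H_s$ of finite codimension, all $q$ near infinity, and all $\xi\in T_qZ$,*
$$\sup\{|dw(\xi)|:w\in\mathcal H,\ \|w\|_s\le1\}\ge c_0e^{s\psi(q)}|\xi|_G .$$
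*The neighbourhood of infinity may depend on $\mathcal H$, but $c_0$ does not.*

*Proof.* Work in the chart $z$ centred at $q$. By Lemma 8 and Taylor's formula, there are uniform constants $c,\epsilon>0$ and a holomorphic quadratic polynomial $P_q$ with $P_q(0)=\psi(q)$ such that
$$\psi\ge\operatorname{Re}P_q+c|z|^2\qquad\text{for }|z|\le\epsilon .$$
Let $l$ be a complex linear form of norm one with $l(\xi)=|\xi|$. Let $\chi$ be a cutoff supported in $|z|<\epsilon$ and equal to $1$ on $|z|\le\epsilon/2$. Put $u=\chi\,l\,e^{sP_q}$. Then $\|u\|_s\le C$ and $\|\bar\partial u\|_s\le Ce^{-c's}$, with $C,c'>0$ independent of $s$ and $q$.

For $q$ near infinity, Lemma 10(b) shows that the minimal solution of $\bar\partial v=\bar\partial u$ satisfies $\|v\|_s\le2Ce^{-c's}$. The function $v$ is holomorphic on $|z|<\epsilon/2$. Cauchy's estimate on the ball of radius $1/s$ gives
$$|dv(0)|\le C's^3e^{-c's}e^{s\psi(q)} .$$
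Fix $s$ so large that the right side is at most $\frac12e^{s\psi(q)}$. Then $w=u-v$ is the orthogonal projection of $u$ onto $\mathcal H_s$. It satisfies $\|w\|_s\le C$ and $|dw(\xi)|\ge\frac12e^{s\psi(q)}|\xi|$.

For each fixed $e\in\mathcal H_s$, we have $\langle w,e\rangle_s=\langle u,e\rangle_s\to0$ as $q\to\infty$. So the component of $w$ in the finite-dimensional space $\mathcal H_s\ominus\mathcal H$ tends to $0$, uniformly in $\xi$. Subtract this component and use (6). ∎

## 5. The holomorphic extension

**Proposition 12.** *There is a holomorphic map $\Psi$ from a collar $\{0<r<r_*\}\subset Z_1$ to $Z_2$ that extends continuously to $r=0$ with boundary value $\phi$.*

*Proof.* Fix $s$ as in Lemma 11 for $Z_2$. Let $\ell$ be a large number, to be chosen in Step 4. Constants written $C$ or $c$ are **independent of $\ell$**. Neighbourhoods of infinity may depend on $\ell$.

**Step 1: transferring holomorphic functions.** Let $\chi$ be a cutoff on $Z_1$ that is supported in the domain of $\Psi_0$ and equals $1$ near infinity. For $w\in\mathcal H_s(Z_2)$, put
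$$\beta_w=\bar\partial(\chi\cdot w\circ\Psi_0).$$
By (6) and Lemma 9, $|\beta_w|\le C_ne^{-n\psi_1}\|w\|_s$ for all $n$. So $w\mapsto\beta_w$ is a bounded linear map into the closed forms in $L^2_{-\ell}(Z_1)$.

Let $\mathcal H$ be the set of $w$ for which $\bar\partial v=\beta_w$ has a solution in $L^2_{-\ell}$. By Lemma 10(a), $\mathcal H$ is closed and has finite codimension, and the minimal solution $v_w$ is a bounded linear function of $w\in\mathcal H$. The function
$$Tw=\chi\cdot w\circ\Psi_0-v_w$$
is holomorphic on $Z_1$. In the charts (BG) we have the interior estimate $|v(0)|\le C(\|v\|_{L^2}+\sup|\bar\partial v|)$. Hence $|v_w|\le C_\ell r^\ell\|w\|_s$ near infinity.

Let $\mathcal E$ be the Hilbert space dual to $\mathcal H$. Define
$$e_2:Z_2\to\mathcal E,\quad e_2(q)w=w(q),\qquad\qquad e_1:Z_1\to\mathcal E,\quad e_1(p)w=Tw(p).$$
Both maps are locally bounded and weakly holomorphic, hence holomorphic. Near infinity,
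$$\|e_1-e_2\circ\Psi_0\|\le C_\ell r^\ell. \tag{7}$$

**Step 2: the nearest point.** Let $p_0$ be near infinity and put $q_0=\Psi_0(p_0)$. In the charts $y$ at $p_0$ and $z$ at $q_0$, put
$$a(y)=e^{-s\psi_2(q_0)}e_1(y),\qquad b(z)=e^{-s\psi_2(q_0)}e_2(z).$$
We may assume $C_\ell r^\ell\le1$ on the chart at $p_0$. By (6), (7) and $r\circ\Psi_0\asymp r$, both $a$ and $b$ are bounded by $C$. So their first two derivatives are bounded by $C$ on the ball of radius $1/2$. Lemma 11 gives $\|db(0)\xi\|\ge c|\xi|$. Also $\|a(0)-b(0)\|\to0$ as $p_0\to\infty$.

Hence, on a ball $|z|\le\epsilon$ with $\epsilon$ independent of $\ell$,
$$\|db(z)\xi\|\ge c|\xi|,\qquad\|b(z)-b(0)\|\ge c|z| .$$
The real Hessian of $z\mapsto\|a(0)-b(z)\|^2$ is
$$2\|db\,\xi\|^2-2\operatorname{Re}\langle a(0)-b,\,d^2b(\xi,\xi)\rangle .$$
It is positive definite on this ball if $\epsilon$ is small and $p_0$ is near infinity.

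Fix $\epsilon'>0$ so that the $G$-ball of radius $\epsilon'$ about $q_0$ always lies in $|z|<\epsilon$. Define $\Psi(p_0)$ to be a minimizer of $q\mapsto\|e_1(p_0)-e_2(q)\|$ on the closed $G$-ball. Any minimizer satisfies $c|z|\le2\|a(0)-b(0)\|$. So it is an interior critical point, and it is unique and nondegenerate by convexity. The implicit function theorem shows that $\Psi$ is smooth near infinity.

We have also shown that $d_G(\Psi,\Psi_0)\to0$ at infinity. Since $G$ dominates a smooth metric on $\overline Z_2$, the map $\Psi$ extends continuously with boundary value $\phi$.

Put $N=e_1-e_2\circ\Psi$. By (7) and minimality,
$$\|N\|\le C_\ell r^\ell. \tag{8}$$

**Step 3: a differential inequality.** In the charts above, write $\Psi$ as $z=z(y)$, and put $n=a-b\circ z$. The range of $db$ is a complex subspace, so the critical point condition says
$$\langle n,b_k\circ z\rangle=0,\qquad b_k=\partial b/\partial z^k,\quad k=1,2 .$$
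Let $\partial$ and $\bar\partial$ stand for $\partial/\partial y^j$ and $\partial/\partial\bar y^j$, with $j=1$ or $2$. Differentiating gives
$$\langle db\,\bar\partial z,b_k\rangle=\langle n,db_k\,\partial z\rangle,\qquad
\langle db\,\partial z,b_k\rangle=\langle\partial a,b_k\rangle+\langle n,db_k\,\bar\partial z\rangle .$$
The Gram matrix of $b_1,b_2$ has inverse bounded by $C$. So at $y=0$,
$$|\bar\partial z|\le C\|n\|\,|\partial z|,\qquad|\partial z|\le C+C\|n\|\,|\bar\partial z| .$$
Since $\|n\|\to0$ at infinity, we conclude that near infinity
$$|\bar\partial z|\le C\|n\|,\qquad\|\bar\partial n\|=\|db\,\bar\partial z\|\le C\|n\|. \tag{9}$$

Restrict to a fibre of $Z_1$, with coordinate $\zeta=\theta+ir$, where $\theta\in\mathbb R/\pi\mathbb Z$. Since $|\partial_{\bar\zeta}|_G\le C/r$, we obtain
$$\|\partial_{\bar\zeta}N\|\le C_1r^{-1}\|N\|\qquad(0<r<r_1). \tag{10}$$
Here $C_1$ is independent of $\ell$, and $r_1$ is independent of the fibre.

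**Step 4: absorption.** Let $W$ be a smooth real function on the cylinder, and let $U$ be smooth, compactly supported and $\mathcal E$-valued. Integration by parts gives
$$\int\|\partial_{\bar\zeta}U\|^2e^W=\int\|\partial_\zeta U+W_\zeta U\|^2e^W+\int W_{\zeta\bar\zeta}\|U\|^2e^W .$$
With $e^W=r^{-4L}e^{-kr}$ we get the Carleman estimate
$$L\int r^{-2}\|U\|^2e^W\le\int\|\partial_{\bar\zeta}U\|^2e^W\qquad\text{for all }k\in\mathbb R. \tag{11}$$

Take $L=2C_1^2+1$. Now fix $\ell\ge2L+1$, large enough for Lemma 10. Let $\chi_1(r)$ equal $1$ for $r\le r_1/2$ and vanish for $r\ge3r_1/4$. By (8), estimate (11) applies to $U=\chi_1N$. Indeed, a further cutoff at $r\sim\varepsilon$ creates an error $O(\varepsilon^{2\ell-4L-1})$, which tends to $0$.

Using (10) and absorbing its right side, we get
$$\int r^{-2}\|\chi_1N\|^2e^W\le2\int|\partial_{\bar\zeta}\chi_1|^2\|N\|^2e^W .$$
The integrand on the right is supported in $r\ge r_1/2$. Hence $\int_{r<r_1/4}\|N\|^2=O(e^{-kr_1/4})$ as $k\to\infty$. So $N=0$ for $r<r_1/4$, on every fibre. By (9), $\Psi$ is holomorphic there. ∎

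## 6. Proof of Theorem 1

**Lemma 13.** *For each $x\in M_1$ there is a continuous map $\delta:\overline{\mathbb D}\to\overline Z_2$ that maps $\mathbb D$ holomorphically into $Z_2$ and equals $\phi$ on $\partial\mathbb D$. Here $\overline{\mathbb D}$ is the fibre of $\overline Z_1$ over $x$.*

*Proof.* We use three classical results.

* A connected complex surface with an exhaustion that is strictly plurisubharmonic near infinity has a *Remmert reduction* $\rho:Z\to Y$. This is a proper holomorphic surjection onto a normal Stein surface, biholomorphic over the complement of a finite set [Gr, N2].
* Such a $Y$ embeds as a closed analytic subspace of some $\mathbb C^d$ [N1].
* Let $Y'$ be a compact subset of a connected normal Stein surface $Y$, with $Y\setminus Y'$ connected. Then holomorphic functions on $Y\setminus Y'$ extend to $Y$ [MP].

By Lemma 8 we have reductions $\rho_j:Z_j\to Y_j$. Embed $Y_2$ in $\mathbb C^d$. A thin collar in $Z_1$ is connected, and $\rho_1$ identifies it with the complement of a compact set in $Y_1$. So $\rho_2\circ\Psi$ extends from this collar to a holomorphic map $Z_1\to\mathbb C^d$. By the identity theorem, the extension takes values in $Y_2$. Let $\gamma:\mathbb D\to Y_2$ be its restriction to the fibre over $x$.

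Near $\partial\mathbb D$, the map $\gamma$ avoids the finite exceptional set. So $\delta=\rho_2^{-1}\circ\gamma$ is defined outside finitely many points of $\mathbb D$. The closure of its graph is an irreducible component of the analytic set $\{(\nu,q):\gamma(\nu)=\rho_2(q)\}$. This curve projects properly and with degree one onto the smooth curve $\mathbb D$, so the projection is an isomorphism. Hence $\delta$ extends holomorphically to $\mathbb D$. Near $\partial\mathbb D$ it equals $\Psi$. ∎

Fix $x\in M_1$. Parametrize $S_xM_1$ by the angle $\theta$, and put
$$\Gamma(\theta)=\phi(x,\theta),\qquad c=\pi\circ\Gamma .$$
We claim that $c$ is constant. The argument is modelled on the classical winding number count for envelopes of lines in the plane.

Lift $\pi\circ\delta$ to a map $U:\overline{\mathbb D}\to\widetilde M_2$. Lift $c$ and $\Gamma$ accordingly, so that $c(\theta)=U(e^{2i\theta})$. By Lemma 7,
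$$\Gamma(\theta+\pi)=\iota\Gamma(\theta),\qquad\dot\Gamma\in\mathbb R_+V_2+\mathbb RF_2. \tag{12}$$

Suppose $c$ is not constant. Then $U$ is not constant, and by (P) its image contains an open set. By Sard's theorem, $U$ attains a regular value $y$ that does not lie on the smooth curve $c$. By (P), all preimages of $y$ count positively. So the loop $c|_{[0,\pi]}$ has winding number
$$n\ge1$$
about $y$ in the plane $\widetilde M_2$.

By Lemma 5, the geodesics issuing from $y$ define a smooth unit vector field $\mathcal R$ on $\widetilde M_2\setminus\{y\}$, of index one at $y$. For a unit vector $v$ based away from $y$, let $\Theta(v)\in\mathbb R/2\pi\mathbb Z$ be the angle from $\mathcal R$ to $v$. Then $V_2\Theta=1$. The field $F_2$ is tangent to the graph of $\mathcal R$, and by reversibility also to the graph of $-\mathcal R$. So $F_2\Theta=0$ wherever $\Theta\in\{0,\pi\}$.

Let $\vartheta:\mathbb R\to\mathbb R$ be a lift of $\Theta\circ\Gamma$. By (12),
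$$\vartheta(\theta+\pi)=\vartheta(\theta)+k\pi\ \text{ with $k$ odd},\qquad\dot\vartheta>0\ \text{ whenever }\vartheta\in\pi\mathbb Z .$$
The second property prevents $\vartheta$ from crossing $\pi\mathbb Z$ downwards. Hence $k\ge1$.

As $\theta$ runs over $[0,2\pi]$, the vector $\mathcal R(c(\theta))$ makes $2n$ turns, and $\Gamma$ makes $k$ turns relative to it. So $\Gamma$ represents $2n+k\ge3$ times the fibre class in $\pi_1(S\widetilde M_2)\cong\mathbb Z$. But the fibre generates the centre of $\pi_1(SM_j)$, so the diffeomorphism $\phi$ sends it to plus or minus the fibre class. This contradiction proves the claim.

Thus $\phi$ maps each fibre into a fibre, and $\pi\circ\phi=f\circ\pi$ for a smooth map $f$. An embedding of a circle into a circle is onto, so $f$ is bijective. It is also a submersion, hence a diffeomorphism. Applying $d\pi$ to $d\phi F_1\in\mathbb R_+F_2$ gives $df(v)\in\mathbb R_+\phi(v)$. So $\phi=f_*$, and $f$ is projective. Undoing the normalization of Lemma 7 proves Theorem 1. ∎

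## 7. Proofs of the corollaries

*Proof of Corollary 2.* The change $(g,E^\flat)\mapsto(e^{2u}g,E^\flat-du)$ leaves the connection (1) unchanged. So the stated conditions are sufficient.

Conversely, apply Theorem 1, and pull back by $f$ so that $f=\mathrm{id}$. The two Weyl connections then have the same unparametrized geodesics. Mettler [Me] proved that on a closed oriented surface of negative Euler characteristic, two Weyl connections with the same unparametrized geodesics coincide, and so do their conformal structures. Hence $g_2=e^{2u}g_1$, and (1) gives $E_2^\flat=E_1^\flat-du$.

Now $F_2=e^{-u}F_1$ and $\phi(p)=\varphi^2_{\tau(p)}p$. Therefore $d\phi F_1=(e^u+F_1\tau)F_2$. If $\phi$ is a conjugacy, then $F_1\tau=1-e^u$. For an Anosov thermostat, a function on $M$ that is a smooth coboundary vanishes identically [DP, Theorem B]. So $u=0$. ∎

*Proof of Corollary 3.* Every automorphism of $\pi_1M$ is induced by a topological self orbit equivalence of a hyperbolic geodesic flow. Together with (D1), this gives a topological orbit equivalence between the two flows that matches the closed geodesics in each free homotopy class.

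By reversibility, the contracting eigenvalue in the class $c$ is $\Lambda_\nabla(c^{-1})^{-1}$. So both eigenvalues agree on all corresponding periodic orbits. An orbit equivalence between smooth transitive Anosov flows on 3-manifolds with this property can be chosen smooth, with the same correspondence of orbits. This is proved in [GLR, appendix], following de la Llave and Pollicott.

Theorem 1 now gives a projective diffeomorphism $f$. It fixes every free homotopy class of oriented loops, so it is isotopic to the identity. ∎
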